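# The slope of the entropy and the heat flow on doubling spaces with a Poincaré inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ambrosio, Gigli and Savaré identified the heat flow of a metric measure space with the Wasserstein gradient flow of the entropy, provided that the slope of the entropy is a lower semicontinuous upper gradient. They verified this under lower Ricci curvature bounds and left lower semicontinuity open for Carnot groups. We prove both properties, with no curvature assumption, on every complete length space with local doubling and a local (1,2)-Poincaré inequality. On these spaces the squared slope equals the Fisher information, and the heat flow is the unique gradient flow of the entropy. The exponent 2 is sharp, and doubling cannot be dropped. We also disprove a conjecture of Casteras, Monsaingeon and Santambrogio on sticky diffusion.

## 1. Introduction

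### 1.1 The problem

Let $(X,d)$ be a complete separable metric space with more than one point. Let $m$ be a Borel measure that is finite and positive on balls. Write $\langle u\rangle_B$ for the $m$-average of $u$ on $B$, $\|\cdot\|$ for the norm of $L^2(m)$, and $|\nabla h|$ for the minimal weak upper gradient of $h\in W^{1,2}(X)$. The *heat flow* $H_t$ is the $L^2$ gradient flow of the Cheeger energy $\frac12\int|\nabla h|^2dm$. It need not be linear.

On the quadratic Wasserstein space $(\mathcal P_2(X),W)$ define, for $\mu=fm$,
$$
\operatorname{Ent}(\mu)=\int f\log f\,dm,\qquad F(\mu)=4\int|\nabla\sqrt f|^2dm,
$$
$$
|\partial\operatorname{Ent}|(\mu)=\limsup_{\nu\to\mu}\frac{(\operatorname{Ent}(\mu)-\operatorname{Ent}(\nu))^+}{W(\mu,\nu)} .
$$
All three are $+\infty$ if $\mu\not\ll m$. The Fisher information $F$ is $+\infty$ if $\sqrt f\notin W^{1,2}$, and the slope is $+\infty$ if $\operatorname{Ent}(\mu)=+\infty$.

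A *gradient flow of the entropy* is a locally absolutely continuous curve $(\mu_t)_{t\ge0}$ with $\operatorname{Ent}(\mu_0)<\infty$ and
$$
\operatorname{Ent}(\mu_T)+\frac12\int_0^T\Big(|\dot\mu_t|^2+|\partial\operatorname{Ent}|^2(\mu_t)\Big)dt\le \operatorname{Ent}(\mu_0)\qquad\text{for all }T\ge0. \tag{1}
$$

The problem is to decide, without curvature bounds, whether $|\partial\operatorname{Ent}|^2=F$ and whether (1) characterizes the heat flow.

### 1.2 Previous results

The Euclidean theory begins with Jordan, Kinderlehrer and Otto [JKO]. The best results known to us are the following.

* **General spaces.** Under a mild volume growth bound, $F\le|\partial\operatorname{Ent}|^2$. Equality is equivalent to lower semicontinuity of the slope on sublevels of the entropy [AGS, Theorems 7.4 and 7.6]. If the slope is lower semicontinuous and is an upper gradient, the two flows coincide [AGS, Theorem 8.5]. For bounded densities, uniqueness and convergence of the JKO scheme hold without these assumptions [AGS, §8].
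* **Lower Ricci bounds.** Both assumptions hold on $CD(K,\infty)$ spaces [G], [AGS, Theorem 9.3].
* **Carnot groups.** The introduction of [AGS] names them as a case where lower semicontinuity of the slope is not known to hold. Juillet [J], for Heisenberg groups, and Ambrosio and Stefani [AS] identified the two flows using the group structure and heat kernel estimates. They obtain the slope identity under an additional assumption on non-horizontal derivatives.
* **Smooth non-convex domains.** Lierl and Sturm [LS] proved the slope identity and identified the flows by conformal convexification. Casteras, Flaim and Monsaingeon [CFM] proved the chain rule using gradient estimates. Both works use lower bounds on the Ricci curvature and on the curvature of the boundary.
* **Metric graphs.** A chain rule and a gradient flow formulation are proved in [EFMM].

### 1.3 New results

We assume the following.

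**(D)** For each $R$ there is $C$ such that $m(B(x,2r))\le C\,m(B(x,r))$ for all $x$ and all $r\le R$.

**(P)** For each $R$ there are $C$ and $\lambda\geq1$ such that
$$\big\langle|u-\langle u\rangle_B|\big\rangle_B\le Cr\,\langle g^2\rangle_{\lambda B}^{1/2}$$
for all balls $B$ of radius $r\le R$, all $u$ integrable on $\lambda B$, and all upper gradients $g$ of $u$. With $p$ in place of $2$, this is called the $(1,p)$-Poincaré inequality.

**(G)** There are $A,a>0$ such that $m(B(x,r))\le Ae^{ar}m(B(x,1))$ for all $x$ and all $r\ge1$.

Condition (G) follows from (D) if $X$ is a length space, if $X$ is bounded, or if $m$ is globally doubling (see §2).

**Theorem 1.** *Assume (D), (P), (G). Then*
$$|\partial\operatorname{Ent}|^2(\mu)=F(\mu)\qquad\text{for every }\mu\in\mathcal P_2(X).$$
*The slope is lower semicontinuous along narrowly convergent sequences with bounded second moments, and in particular with respect to $W$.*

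Displacement convexity is replaced by a version of the HWI inequality of Otto and Villani [OV].

**Theorem 2.** *Assume (D), (P), (G). There is $C$ such that, for all $\mu=fm$ and $\nu=km$ in $\mathcal P_2(X)$ with $F(\mu)<\infty$ and $\operatorname{Ent}(\nu)<\infty$,*
$$
\operatorname{Ent}(\mu)-\operatorname{Ent}(\nu)+\|\sqrt f-\sqrt k\|^2\le C\,W(\mu,\nu)\big(1+\sqrt{F(\mu)}\big). \tag{2}
$$
*If the constants in (D) and (P) do not depend on $R$, then $1+\sqrt F$ can be replaced by $\sqrt F$.*

**Theorem 3.** *Assume (D), (P), (G).*

*(i) Let $(\mu_t)_{t\in[0,T]}$ be absolutely continuous, with $\operatorname{Ent}(\mu_0)<\infty$ and $\int_0^T\sqrt{F(\mu_t)}\,|\dot\mu_t|\,dt<\infty$. Then*
$$|\operatorname{Ent}(\mu_t)-\operatorname{Ent}(\mu_s)|\le\int_s^t\sqrt{F(\mu_r)}\,|\dot\mu_r|\,dr\qquad(0\le s\le t\le T).$$

*(ii) From every $\mu_0=f_0m\in\mathcal P_2(X)$ of finite entropy there is exactly one gradient flow of the entropy. It is $\mu_t=(H_tf_0)m$, and it satisfies (1) with equality.*

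*(iii) The JKO scheme started at such a $\mu_0$ converges narrowly to $\mu_t$ at every time $t$, as the time step tends to zero.*

The hypotheses hold for:

* all Carnot groups, and all compact connected sub-Riemannian manifolds with a smooth positive measure (see [HKo, §11]);
* closures of bounded Lipschitz domains;
* $\mathbb R^N$ with a Muckenhoupt $A_2$ weight [FKS].

They are also preserved by bi-Lipschitz changes of $d$, and by multiplying $m$ by $e^{-U}$ with $U$ bounded and merely measurable.

Theorem 1 therefore answers the question left open in [AGS] for Carnot groups. To our knowledge it is new already for the Heisenberg group. Theorem 3 extends the identification of [J, AS] to spaces with no group structure, and that of [LS] to domains with Lipschitz boundary.

**Theorem 4 (sharpness).**

*(a) There is a compact geodesic doubling space, satisfying the $(1,p)$-Poincaré inequality for every $p>2$, with a measure $\mu_0$ of bounded density such that $F(\mu_0)=0<|\partial\operatorname{Ent}|(\mu_0)$. No gradient flow of the entropy starts from $\mu_0$.*

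*(b) There is a compact geodesic space, satisfying (G) and the $(1,1)$-Poincaré inequality, with a measure of finite entropy, finite Fisher information and infinite slope.*

*(c) The slope identity for sticky-reflecting diffusion conjectured in [CMS, Conjecture 2] is false.*

### 1.4 Method

Having no displacement convexity, Casteras, Monsaingeon and Santambrogio [CMS, Theorem 1] study the slope by transferring a little mass across a thin layer and comparing the entropy gained with the transport cost. This gives lower bounds for the slope, and we use it in that form for Theorem 4.

For Theorems 1 and 2 we need upper bounds. We regard an arbitrary competitor $\nu$ as a superposition of transfers $x\to y$, assign an entropy gain to each transfer, and bound that gain by a multiple of $d(x,y)$. The gain is logarithmic in the density, so Hajłasz's pointwise inequality for Sobolev functions [H] is not enough. Lemma 5 provides the logarithmic version that is needed.

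## 2. Preliminaries

Assume (D), (P), (G) until §7. Then $X$ is proper and connected. The usual definitions of $W^{1,2}$ and of $|\nabla h|$ agree [AGS2]. Minimal weak upper gradients are local: $|\nabla u|=|\nabla v|$ a.e. on $\{u=v\}$. By (D), the Lebesgue differentiation theorem holds, and the maximal operator over balls of bounded radius is bounded on $L^p$ for $p>1$.

We use the following published results.

**(R1)** [KZ], in the local form of [BB, Theorem 5.3]. There are $q\in[1,2)$, $r_0>0$, $C$ and $\sigma$ such that
$$\big\langle|h-\langle h\rangle_B|\big\rangle_B\le Cr\,\langle|\nabla h|^q\rangle_{\sigma B}^{1/q}$$
for all $h\in W^{1,2}$ and all balls of radius $r\le r_0$. If the constants in (D) and (P) do not depend on $R$, this holds for all radii.

**(R2)** [C, Theorem 6.1]. If $u$ is Lipschitz, then $|\nabla u|=\operatorname{lip}u$ a.e., where $\operatorname{lip}u(x)=\limsup_{y\to x}|u(y)-u(x)|/d(x,y)$.

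**(R3)** [AGS, Lemma 4.10 and Theorem 7.4]. As a function of the density, $F$ is convex and lower semicontinuous in $L^1(m)$. Moreover $F\le|\partial\operatorname{Ent}|^2$. These facts need only (G).

**(R4)** [AGS, §4 and Theorem 8.5(i)]. The map $H_t$ is an $L^1$ contraction on $L^1\cap L^2$, so it extends to $L^1$. Suppose that the slope is $W$-lower semicontinuous. If $f_0\in L^2$ and $f_0m\in\mathcal P_2$, then $(H_tf_0)m$ is a gradient flow of the entropy.

Multiplying $d$ by a constant affects neither the hypotheses nor the conclusions. We therefore assume $r_0\ge2$. Fix a doubling constant $K\ge2$ for radii at most $2$, and set $V(x)=m(B(x,1))$.

**Condition (G) in length spaces.** By (D) there is $N_0$ such that each ball $B(z,2)$ is covered by $N_0$ unit balls, each of measure at most $N_0V(z)$. In a length space, $B(x,n+1)$ lies in the open $1$-neighbourhood of $B(x,n)$. By induction, $B(x,n)$ is covered by $N_0^{n-1}$ unit balls, each of measure at most $N_0^{n-1}V(x)$. This gives (G). The bounded and globally doubling cases are immediate.

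**Consequences of (G).** Summing over annuli gives
$$
\int e^{-c\,d(x,z)}dm(z)\le C_cV(x)\qquad(c>a). \tag{3}
$$
Also $V(y)\le Ae^{a}e^{a\,d(y,z)}V(z)$. Set $\kappa=2a+1$ and
$$
\mathcal Th(y)=\int \frac{e^{-\kappa d(y,z)}}{V(z)}\,h(z)\,dm(z).
$$
The two estimates show that the kernel has uniformly bounded integrals in each variable. By Schur's test, $\mathcal T$ is bounded on $L^2(m)$.

Fix $o\in X$, put $b=a+1$, and let $\tilde m=c_0e^{-b\,d(o,\cdot)}m$ be normalized to have mass one. Then
$$
\operatorname{Ent}(\mu)=\operatorname{Ent}(\mu\,|\,\tilde m)-b\int d(o,\cdot)\,d\mu+\log c_0. \tag{4}
$$
This formula has three standard consequences:

* The negative part of $f\log f$ is integrable whenever $fm\in\mathcal P_2$.
* The entropy is narrowly lower semicontinuous on sets with bounded second moments.
* Densities with bounded entropy and bounded second moments form a relatively weakly compact subset of $L^1(m)$.

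## 3. A logarithmic two-point inequality

**Lemma 5.** *Let $0\le h\in W^{1,2}(X)$. There are a set $Z$ of full measure and nonnegative functions $\alpha$, $\beta$ and $\beta_\delta\le\beta$ (for $0<\delta\le1$), finite on $Z$, with the following properties.*

*(i) If $x,y\in Z$, $h(x)>0$ and $r=d(x,y)$, then*
$$
h(x)\,e^{-r\alpha(x)}\le h(y)+r\beta(y). \tag{5}
$$
*If $r\le\delta$, the same holds with $\beta_\delta$ in place of $\beta$.*

*(ii) $\|h\alpha\|+\|\beta\|\le C(\|\nabla h\|+\|h\|)$, with $C$ independent of $h$.*

*(iii) $\int_{\{h=0\}}\beta_\delta^2\,dm\to0$ as $\delta\to0$.*

*If the constants in (D) and (P) do not depend on $R$, the term $\|h\|$ in (ii) can be omitted.*

**Proof.** We use the sharp maximal function (compare [HKi])
$$
S_\delta(x)=\sup_{0<r\le\delta}\frac1r\Big\langle\big|h-\langle h\rangle_{B(x,r)}\big|\Big\rangle_{B(x,r)},\qquad 0<\delta\le2 .
$$
By (R1) and the maximal theorem in $L^{2/q}$, we have $\|S_2\|\le C\|\nabla h\|$. By (R1) and Lebesgue differentiation, $\lim_{\delta\to0}S_\delta\le C|\nabla h|$ a.e. By locality, this limit vanishes a.e. on $\{h=0\}$.

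Let $Z$ be the set of Lebesgue points of $h$ at which $S_2$ and $\mathcal Th$ are finite. With $c_1=4K\log(2K)$, define
$$
\alpha=c_1\frac{S_2}{h}+2\kappa,\qquad \beta_\delta=4K^2S_{2\delta},\qquad \beta=\beta_1+K\,\mathcal Th,
$$
and set $\alpha=0$ on $\{h=0\}$. Then (ii) holds, and (iii) follows by dominated convergence. It remains to prove (i), which is trivial for $r=0$.

For $x\in Z$ and $\rho\le2$, comparing averages on the balls $B(x,2^{-j}\rho)$ gives
$$
\big|\langle h\rangle_{B(x,\rho)}-h(x)\big|\le\sum_{j\ge0}K\,2^{-j}\rho\,S_\rho(x)=2K\rho\,S_\rho(x). \tag{6}
$$

*Step 1: averages decay at most exponentially.* We claim that
$$
\langle h\rangle_{B(x,r)}\ge h(x)\exp\!\Big(-c_1r\,\frac{S_2(x)}{h(x)}\Big)\qquad(0<r\le1). \tag{7}
$$
Put $t=4KrS_2(x)/h(x)$, so that the right side equals $(2K)^{-t}h(x)$.

If $t\le1$, then (6) gives
$$\langle h\rangle_{B(x,r)}\ge(1-t/2)h(x)\ge e^{-t}h(x)\ge(2K)^{-t}h(x).$$

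If $t>1$, choose the integer $j\ge1$ with $2^{j-1}<t\le2^j$. Then $j\le t$. By (6), the average of $h$ on $B(x,2^{-j}r)$ is at least $h(x)/2$. Since $h\ge0$, doubling gives
$$\langle h\rangle_{B(x,r)}\ge \tfrac12K^{-j}h(x)\ge(2K)^{-t}h(x).$$
This proves (7).

*Step 2: the case $r=d(x,y)\le1$.* We have $B(x,r)\subset B(y,2r)\subset B(x,4r)$, so
$$\big|\langle h\rangle_{B(x,r)}-\langle h\rangle_{B(y,2r)}\big|\le2K^2r\,S_{2r}(y).$$
Adding (6) at $y$ with $\rho=2r$ gives
$$\langle h\rangle_{B(x,r)}\le h(y)+4K^2r\,S_{2r}(y).$$
Together with (7), this proves (5) with $\beta_\delta$ for every $\delta\in[r,1]$.

*Step 3: the case $r>1$.* For $z\in B(x,1)$ we have $V(z)\le KV(x)$ and $d(y,z)\le2r$. Using (7) with radius $1$,
$$
r\beta(y)\ge K\,\mathcal Th(y)\ge e^{-2\kappa r}\langle h\rangle_{B(x,1)}\ge h(x)e^{-r\alpha(x)} .
$$

If the constants do not depend on $R$, Steps 1 and 2 work at all radii. In that case take $\alpha=c_1S_\infty/h$ and $\beta=4K^2S_\infty$, and require $S_\infty<\infty$ on $Z$. ∎

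## 4. The gain of a transfer, and proof of Theorem 2

Let $\mu=h^2m$ and $\nu=w^2m$ be in $\mathcal P_2$, with $h,w\ge0$, $F(\mu)<\infty$ and $\operatorname{Ent}(\nu)<\infty$. Let $\pi$ be an optimal plan from $\mu$ to $\nu$, and apply Lemma 5 to $h$. Both marginals are absolutely continuous. Hence $\pi$-a.e. pair $(x,y)$ satisfies $x,y\in Z$, $h(x)>0$ and $w(y)>0$.

Define the gain of the transfer $x\to y$ by
$$
\Psi(x,y)=\log\frac{h(x)}{w(y)}+1-\frac{h(y)}{w(y)} .
$$
Its negative part is $\pi$-integrable. Since
$$\int \frac{h(y)}{w(y)}\,d\pi=\int hw\,dm=1-\tfrac12\|h-w\|^2,$$
we have the following identity in $(-\infty,+\infty]$:
$$
\operatorname{Ent}(\mu)-\operatorname{Ent}(\nu)+\|h-w\|^2=2\int\Psi\,d\pi. \tag{8}
$$

For every $s>0$, the inequality $\log(s/w)\le s/w-1$ gives
$$
\Psi(x,y)\le\log\frac{h(x)}{s}+\frac{s-h(y)}{w(y)}. \tag{9}
$$
Take $s=h(x)e^{-d(x,y)\alpha(x)}$ and use (5). This yields
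$$
\Psi(x,y)\le d(x,y)\Big(\alpha(x)+\frac{\beta(y)}{w(y)}\Big), \tag{10}
$$
and $\beta$ may be replaced by $\beta_\delta$ when $d(x,y)\le\delta$.

The unknown density $w^2$ now cancels:
$$\int\alpha(x)^2d\pi=\|h\alpha\|^2,\qquad \int\frac{\beta(y)^2}{w(y)^2}\,d\pi\le\|\beta\|^2 .$$
By Cauchy–Schwarz, $\int\Psi\,d\pi\le W(\mu,\nu)(\|h\alpha\|+\|\beta\|)$. Since $\|h\|=1$ and $2\|\nabla h\|=\sqrt{F(\mu)}$, Theorem 2 follows from (8) and Lemma 5(ii). ∎

Taking for $\nu$ the normalized restriction of $m$ to a ball shows that $F(\mu)<\infty$ implies $\operatorname{Ent}(\mu)<\infty$.

## 5. Proof of Theorem 1

By (R3), it suffices to show that $|\partial\operatorname{Ent}|(\mu)\le2\|\nabla h\|$ when $\mu=h^2m$ and $0\le h\in W^{1,2}$. We may assume that the slope is positive.

Choose $\nu_n=w_n^2m$ such that
$$
0<W_n:=W(\mu,\nu_n)\to0,\qquad 0\le\frac{\operatorname{Ent}(\mu)-\operatorname{Ent}(\nu_n)}{W_n}\to|\partial\operatorname{Ent}|(\mu).
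$$
By (2), $\|h-w_n\|\to0$. Hence **$\nu_n\to\mu$ in total variation**. Let $\pi_n$ be optimal plans and $\Psi_n$ the corresponding gains. By (8),
$$
\tfrac12|\partial\operatorname{Ent}|(\mu)\le\limsup_n\frac1{W_n}\int\Psi_n\,d\pi_n. \tag{11}
$$

**A large set on which $h$ is Lipschitz.** Fix $\varepsilon\in(0,1)$. The function $\alpha^2+\beta^2/h^2$ is $\mu$-integrable. So there is $\eta>0$ such that, for Borel functions $\theta$,
$$
0\le\theta\le1,\quad\int\theta\,d\mu\le3\eta\quad\Longrightarrow\quad\int\theta\,\Big(\alpha^2+\frac{\beta^2}{h^2}\Big)d\mu\le\varepsilon^2. \tag{12}
$$
Choose $L$ so large that the set
$$E=\{x\in Z:\ L^{-1}\le h(x)\le L,\ \alpha(x)\le L,\ \beta(x)\le L\}$$
satisfies $\mu(X\setminus E)\le\eta$.

By (5) and $1-e^{-t}\le t$, the restriction of $h$ to $E$ is $(L^2+L)$-Lipschitz. Extend it to a Lipschitz function $u:X\to[L^{-1},L]$. For $\delta\in(0,1]$ put
$$
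\ell_\delta(x)=\sup_{0<d(x,y)<\delta}\frac{|\log u(x)-\log u(y)|}{d(x,y)} .
$$
These functions are uniformly bounded and decrease to $(\operatorname{lip}u)/u$ as $\delta\downarrow0$. By (R2) and locality, the limit equals $|\nabla h|/h$ a.e. on $E$. Therefore
$$
\lim_{\delta\to0}\int_E\ell_\delta^2\,d\mu\le\|\nabla h\|^2. \tag{13}
$$

Fix $\delta$ and split $X\times X$ into three regions.

**Region I: $d(x,y)<\delta$, and both $x$ and $y$ lie in $E$.** Taking $s=h(y)$ in (9) gives
$$\Psi_n(x,y)\le\log u(x)-\log u(y)\le d(x,y)\,\ell_\delta(x).$$
This is the estimate used for Lipschitz densities in [AGS, §7]. It gives
$$
\frac1{W_n}\int_{\rm I}\Psi_n\,d\pi_n\le\Big(\int_E\ell_\delta^2\,d\mu\Big)^{1/2}. \tag{14}
$$

**Region II: $d(x,y)<\delta$, and $x$ or $y$ lies outside $E$.** The restriction of $\pi_n$ to this region has marginals $\theta_n\mu$ and $\theta_n'\nu_n$, with $0\le\theta_n,\theta_n'\le1$. Its mass is at most $\mu(X\setminus E)+\nu_n(X\setminus E)$. By convergence in total variation, both $\int\theta_n\,d\mu$ and $\int\theta_n'\,d\mu$ are at most $3\eta$ for large $n$.

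Put $e_\delta=\big(\int_{\{h=0\}}\beta_\delta^2\,dm\big)^{1/2}$. By (12),
$$
\int_{\rm II}\alpha(x)^2d\pi_n\le\varepsilon^2,\qquad
\int_{\rm II}\frac{\beta_\delta(y)^2}{w_n(y)^2}\,d\pi_n\le\int\theta_n'\beta_\delta^2\,dm\le\varepsilon^2+e_\delta^2 .
$$
So (10), with $\beta_\delta$, gives for large $n$
$$
\frac1{W_n}\int_{\rm II}\Psi_n\,d\pi_n\le2\varepsilon+e_\delta. \tag{15}
$$

**Region III: $d(x,y)\ge\delta$.** Take $s=\varepsilon h(x)e^{-d(x,y)\alpha(x)}$ in (9). By (5), $s-h(y)\le\varepsilon\,d(x,y)\beta(y)$. Hence
$$
\Psi_n(x,y)\le d(x,y)\Big(\alpha(x)+\frac{\log(1/\varepsilon)}{\delta}+\varepsilon\frac{\beta(y)}{w_n(y)}\Big).
$$
We have $\pi_n({\rm III})\le W_n^2/\delta^2\to0$. The function $\alpha+\delta^{-1}\log(1/\varepsilon)$ is a fixed element of $L^2(\mu)$, and every $\pi_n$ has first marginal $\mu$. So the $\pi_n$-integral of its square over Region III tends to zero. Therefore
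$$
\limsup_n\frac1{W_n}\int_{\rm III}\Psi_n\,d\pi_n\le\varepsilon\|\beta\|. \tag{16}
$$

**Conclusion.** Insert (14)–(16) into (11):
$$
\tfrac12|\partial\operatorname{Ent}|(\mu)\le\Big(\int_E\ell_\delta^2\,d\mu\Big)^{1/2}+e_\delta+\varepsilon(2+\|\beta\|).
$$
Let $\delta\to0$, using (13) and Lemma 5(iii). Then let $\varepsilon\to0$. This proves $|\partial\operatorname{Ent}|^2=F$.

**Lower semicontinuity.** Let $\mu_n\to\mu$ narrowly, with bounded second moments. Passing to a subsequence, we may assume that $F(\mu_n)$ is bounded and converges to its lower limit. By (2) with a fixed $\nu$, the entropies are bounded. The densities therefore converge weakly in $L^1(m)$. By (R3), $F$ is convex and strongly lower semicontinuous, hence weakly lower semicontinuous. Thus $F(\mu)\le\liminf F(\mu_n)$. ∎

## 6. Proof of Theorem 3

**(i) The chain rule.** The argument is a variant of [AGS1, Theorem 1.2.5]. Constant curves are trivial. After reparametrizing by arc length [AGS1, Lemma 1.1.4], we may assume that the curve is $1$-Lipschitz with unit speed a.e.

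Put $\varphi(t)=\operatorname{Ent}(\mu_t)$ and $G(t)=C(1+\sqrt{F(\mu_t)})$, with $C$ from (2). Then $G$ is integrable, $\varphi$ is lower semicontinuous, and $\varphi$ is finite wherever $G$ is. By (2),
$$\varphi(s)\le\varphi(t)+G(s)|s-t|\qquad(s\ne t).$$

Fix $s<t$ and divide $[s,t]$ into consecutive intervals $I_1,\dots,I_n$ of equal length $l$. Choose $s_i$ in the interior of $I_i$ with $l\,G(s_i)\le\int_{I_i}G$. Then
$$\varphi(s_i)\le\varphi(s_{i+1})+2\int_{I_i}G\quad(i<n),\qquad \varphi(s_n)\le\varphi(t)+\int_{I_n}G.$$
Sum these inequalities and let $n\to\infty$. Since $s_1\to s$, lower semicontinuity gives $\varphi(s)\le\varphi(t)+2\int_s^tG$. Reversing time gives the same bound with $\varphi(s)$ and $\varphi(t)$ exchanged.

Hence $\varphi$ is finite and absolutely continuous. At an interior point of differentiability, the definition of the slope gives $|\varphi'(t)|\le|\partial\operatorname{Ent}|(\mu_t)$. Theorem 1 now gives (i).

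By (i) and Young's inequality, every absolutely continuous curve with $\operatorname{Ent}(\mu_0)<\infty$ satisfies
$$
\operatorname{Ent}(\mu_T)+\frac12\int_0^T\big(|\dot\mu_t|^2+F(\mu_t)\big)dt\ge\operatorname{Ent}(\mu_0). \tag{17}
$$
So every gradient flow satisfies (1) with equality.

**(ii) The heat flow is a gradient flow.** Let $f^n=c_n\min(f_0,n)$, with $c_n$ chosen to give mass one. Then $f^n\to f_0$ in $L^1$, and the entropies and second moments converge. By Theorem 1 and (R4), the curves $\mu^n_t=(H_tf^n)m$ satisfy (1). They converge in total variation to $\mu_t=(H_tf_0)m$.

By (4), $\operatorname{Ent}(\mu^n_t)\ge-C-b\,W(\mu^n_t,\mu^n_0)$. Combined with (1), this gives
$$
\frac{W^2(\mu_t^n,\mu^n_0)}{2t}\le\frac12\int_0^t|\dot\mu^n_r|^2dr\le C'+b\,W(\mu_t^n,\mu_0^n).
$$
On each interval $[0,T]$, the second moments are therefore bounded and the speeds $|\dot\mu^n|$ are bounded in $L^2(0,T)$.

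Pass to a subsequence along which the speeds converge weakly to some $v$. Narrow lower semicontinuity of $W$ gives $W(\mu_s,\mu_t)\le\int_s^tv$. So $(\mu_t)$ is absolutely continuous, with $|\dot\mu|\le v$ a.e. Lower semicontinuity of the $L^2$ norm, of the entropy and of $F$, together with Fatou's lemma, gives (1) for $(\mu_t)$.

**Uniqueness.** We use Gigli's argument [G]. Let $(\mu_t)$ and $(\nu_t)$ be gradient flows from the same point, and suppose $\mu_T\ne\nu_T$. The function $W^2$ is jointly convex, $F$ is convex, and the entropy is strictly convex. So the curve $\frac12(\mu_t+\nu_t)$ satisfies (1) with strict inequality at $T$. This contradicts (17).

**(iii) The JKO scheme.** Each step minimizes $\operatorname{Ent}+\frac1{2\tau}W^2(\cdot,\mu^\tau_j)$, where $\mu^\tau_j$ is the previous step. We apply [AGS1, Proposition 2.2.3 and Theorem 2.3.3] with the narrow topology. These results require the following.

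* The functional is coercive and narrowly lower semicontinuous on $W$-bounded sets. This follows from (4).
* Bounded subsets of its sublevels are narrowly relatively compact. This holds because $X$ is proper.
* The relaxed slope is a strong upper gradient. By Theorem 1 the relaxed slope is $\sqrt F$, so this is (i).

Their conclusion is that every sequence $\tau\to0$ has a subsequence along which the piecewise constant interpolants converge narrowly, at all times, to a solution of (1). By (ii) the limit is always $(H_tf_0)m$, so the whole family converges. ∎

## 7. Proof of Theorem 4

### (a) The exponent 2 is sharp

Let $X=[-1,1]$ and $m=|x|\,dx$, a doubling probability measure. For $p>2$ the weight $|x|$ is in $A_p$. Hence, on any interval $J$,
$$
\big\langle|u-\langle u\rangle_J|\big\rangle_J\le\int_Jg\,dx\le\Big(\int_Jg^pdm\Big)^{\frac1p}\Big(\int_J|x|^{-\frac1{p-1}}dx\Big)^{1-\frac1p}\le C_p|J|\,\langle g^p\rangle_J^{1/p}.
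$$

Let $\mu_0=2\cdot\mathbf 1_{[0,1]}\,m$. Define Lipschitz functions by $\chi_n=0$ on $[0,1]$ and
$$\chi_n(x)=\Big(1-\frac1n\log\log\frac e{|x|}\Big)^+\qquad(-1\le x<0).$$
Then $\chi_n\uparrow\mathbf 1_{[-1,0)}$, and
$$
\int|\chi_n'|^2\log\frac e{|x|}\,dm=\frac1n. \tag{18}
$$
The functions $\sqrt2(1-\chi_n)$ converge in $L^2(m)$ to the square root of the density of $\mu_0$, and their energies tend to zero. So $F(\mu_0)=0$.

Now reflect half of the mass of $\mu_0$ on $[0,r]$ to $[-r,0]$. The new density equals $1$ on $[-r,r]$, so the entropy drops by $r^2\log2$. The squared transport cost is at most $\int_0^r(2x)^2x\,dx=r^4$. Thus $|\partial\operatorname{Ent}|(\mu_0)\ge\log2$.

Suppose that $\mu_t=h_t^2m$ is a gradient flow from $\mu_0$. By (1) and (R3), $\int_0^T(|\dot\mu_t|^2+F(\mu_t))\,dt<\infty$. When $F(\mu_t)<\infty$, the function $h_t$ is locally absolutely continuous away from $0$. Cauchy–Schwarz on each half of $X$ then gives
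$$h_t(x)^2\le C\big(1+F(\mu_t)\big)\log\frac e{|x|}.$$
Test the continuity equation [AGS1, Theorem 8.3.1] with $\chi_n$. This is justified by mollification, since each $\mu_t$ is absolutely continuous. By (18),
$$
\int\chi_n\,d\mu_T\le\int_0^T\|\chi_n'\|_{L^2(\mu_t)}|\dot\mu_t|\,dt\le\frac{C}{\sqrt n}\int_0^T\sqrt{1+F(\mu_t)}\,|\dot\mu_t|\,dt\longrightarrow0 .
$$
So $\mu_T$ is concentrated on $[0,1]$. Among such measures, $\mu_0$ is the unique minimizer of the entropy. Hence $\mu_T=\mu_0$ for all $T$. Then (1) forces $|\partial\operatorname{Ent}|(\mu_0)=0$, a contradiction.

### A common construction for (b) and (c)

We take $\mu=\sum_n\mu_n$, where the $\mu_n$ are disjoint rescaled copies of a smooth bump. They have geometrically decreasing widths $r_n$ and masses
$$M_n=c\,r_n^2\,n^{-3/2},$$
with $c$ chosen to give total mass one. In both examples the entropy is finite, because its $n$-th term is $O(n^2M_n)$. The Fisher information is at most $C\sum M_n/r_n^2<\infty$.

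Suppose that, for large $n$, the bump $\mu_n$ can be moved a distance $O(r_n)$ so that the entropy drops by at least $nM_n$. Then
$$
|\partial\operatorname{Ent}|(\mu)\ge\limsup_n\frac{nM_n}{Cr_n\sqrt{M_n}}=\limsup_n c'n^{1/4}=\infty. \tag{19}
$$

### (b) Doubling cannot be dropped

Let $X=[0,1]$. Let $m$ have Lebesgue density $e^{-n^2}$ on $(2^{-n-1},2^{-n}]$, for $n\ge0$. Condition (G) is trivial.

The density is nondecreasing. So if $J$ is an interval with endpoints $s<t$, and $g$ is an upper gradient of $u$ with $\int_Jg\,dm<\infty$, then
$$
\int_J|u-u(t^-)|\,dm\le\int_Jg(z)\,m([s,z])\,dz\le|J|\int_Jg\,dm .
$$
This gives the $(1,1)$-Poincaré inequality.

Fix $0\le\psi\in C_c^\infty(\frac12,1)$ with $\int\psi^2dx=1$. For even $n\ge2$ put $r_n=2^{-n}$ and $\mu_n=M_nr_n^{-1}\psi(x/r_n)^2dx$. The map $x\mapsto2x$ moves $\mu_n$ by at most $r_n$, into an interval that carries no mass of $\mu$. The entropy drops by
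$$M_n\big(\log2+n^2-(n-1)^2\big)\ge nM_n.$$
So (19) applies.

### (c) Sticky diffusion

In [CMS], $X=\overline\Omega$ for a smooth bounded convex domain $\Omega\subset\mathbb R^N$ with $N\ge2$, and
$$m=\mathcal L^N|_\Omega+\mathcal H^{N-1}|_{\partial\Omega}.$$
Write $\mu=\omega+\gamma$ for the interior and boundary parts. The dissipation $\mathcal D(\mu)$ is the sum of the Fisher informations of $\omega$ and $\gamma$ if $\gamma$ is the trace of $\omega$, and is $+\infty$ otherwise. It is proved there that $|\partial\operatorname{Ent}|^2\ge\mathcal D$, and equality is conjectured.

Fix $z\in\partial\Omega$ with inward unit normal $\mathbf n$. Put $r_n=4^{-n}$ and $x_n=z+2r_n\mathbf n$. For $n\ge n_0$ the balls $B(x_n,r_n)$ are disjoint and lie in $\Omega$. Take $0\le\psi\in C_c^\infty(B(0,1))$ with $\int\psi^2dx=1$, and set
$$
\mu_n=M_nr_n^{-N}\,\psi\Big(\frac{x-x_n}{r_n}\Big)^2dx\qquad(n\ge n_0).
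$$
Then $\gamma=0$ and $\sqrt\omega\in H^1_0(\Omega)$. So the trace condition holds and $\mathcal D(\mu)<\infty$.

Move $\mu_n$ to the uniform measure of mass $M_n$ on $\partial\Omega\cap B(z,r_n)$. This set has area comparable to $r_n^{N-1}$, and no mass travels farther than $4r_n$. The entropy drops by
$$
M_n\Big(\log\frac{M_n}{r_n^{N}}-\log\frac{M_n}{r_n^{N-1}}+O(1)\Big)=M_n\big(n\log4+O(1)\big).
$$
By (19), $|\partial\operatorname{Ent}|(\mu)=\infty$, although $\mathcal D(\mu)<\infty$. ∎

The sticky reference measure is not doubling, so this example is consistent with Theorem 1. It does not affect the theorems proved in [CMS].

## References

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below*, Invent. Math. 195 (2014). arXiv:1106.2090.

[AGS1] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

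[AGS2] L. Ambrosio, N. Gigli, G. Savaré, *Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces*, Rev. Mat. Iberoam. 29 (2013).

[AS] L. Ambrosio, G. Stefani, *Heat and entropy flows in Carnot groups*, Rev. Mat. Iberoam. 36 (2020). arXiv:1801.01300.

[BB] A. Björn, J. Björn, *Local and semilocal Poincaré inequalities on metric spaces*, J. Math. Pures Appl. 119 (2018). arXiv:1703.00752.

[C] J. Cheeger, *Differentiability of Lipschitz functions on metric measure spaces*, Geom. Funct. Anal. 9 (1999).

[CFM] J.-B. Casteras, M. Flaim, L. Monsaingeon, *Entropy and Fisher information in non-convex domains: one chain to rule them all*. arXiv:2512.05826.

[CMS] J.-B. Casteras, L. Monsaingeon, F. Santambrogio, *Sticky-reflecting diffusion as a Wasserstein gradient flow*. arXiv:2401.16842.

[EFMM] M. Erbar, D. Forkert, J. Maas, D. Mugnolo, *Gradient flow formulation of diffusion equations in the Wasserstein space over a metric graph*, Netw. Heterog. Media 17 (2022).

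[FKS] E. Fabes, C. Kenig, R. Serapioni, *The local regularity of solutions of degenerate elliptic equations*, Comm. Partial Differential Equations 7 (1982).

[G] N. Gigli, *On the heat flow on metric measure spaces: existence, uniqueness and stability*, Calc. Var. Partial Differential Equations 39 (2010).

[H] P. Hajłasz, *Sobolev spaces on an arbitrary metric space*, Potential Anal. 5 (1996).

[HKi] P. Hajłasz, J. Kinnunen, *Hölder quasicontinuity of Sobolev functions on metric spaces*, Rev. Mat. Iberoam. 14 (1998).

[HKo] P. Hajłasz, P. Koskela, *Sobolev met Poincaré*, Mem. Amer. Math. Soc. 145 (2000).

[J] N. Juillet, *Diffusion by optimal transport in Heisenberg groups*, Calc. Var. Partial Differential Equations 50 (2014).

[JKO] R. Jordan, D. Kinderlehrer, F. Otto, *The variational formulation of the Fokker–Planck equation*, SIAM J. Math. Anal. 29 (1998).

[KZ] S. Keith, X. Zhong, *The Poincaré inequality is an open ended condition*, Ann. of Math. 167 (2008).

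[LS] J. Lierl, K.-T. Sturm, *Neumann heat flow and gradient flow for the entropy on non-convex domains*, Calc. Var. Partial Differential Equations 57 (2018). arXiv:1704.04164.

[OV] F. Otto, C. Villani, *Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality*, J. Funct. Anal. 173 (2000).
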